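\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\te}{\theta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\fy}{\varphi}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\I}{\infty}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\lea}{\lessapprox}
\newcommand{\gea}{\gtrapprox}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\LR}[1]{{\langle #1 \rangle}}
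\newcommand{\EQ}[1]{\begin{equation}\begin{split} #1 \end{split}\end{equation}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Large energy scattering for Klein-Gordon-Zakharov]
{Large energy scattering\\ for the Klein-Gordon-Zakharov system\\ with slow sound and no symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the 3D Klein-Gordon-Zakharov system with ion sound speed $\al<1$, we show that a bounded solution of any size either scatters or has a soliton-like limit moving no faster than sound. For $\al\le1/15$ we deduce the dichotomy between scattering and blow-up below the ground state. No symmetry or weight is assumed. Scattering is proved when the ion data have an arbitrarily small amount of negative regularity, and decay in $L^4$ is proved in the whole energy space. The proof combines a global trilinear estimate, a large data theorem for a critical three-wave system, and virial identities on tilted hyperplanes.
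\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the long time behavior of large solutions to the 3D Klein-Gordon-Zakharov system
\EQ{\label{KGZ}
\begin{cases}\ddot u-\Delta u+u=nu,\\ \ddot n/\al^2-\Delta n=-\Delta u^2,\end{cases}}
where $u$ and $n$ are real valued and the ion sound speed satisfies $0<\al<1$, as it does in a plasma. The data lie in the energy space,
\EQ{\label{data}
(u,\dot u,n,\dot n)(0)=(u_0,u_1,n_0,n_1)\in H^1\times L^2\times L^2\times\dot H^{-1}.}
With $D=\sqrt{-\Delta}$, the conserved energy is
\[
E=\int_{\R^3}(e_0-nu^2)\,dx,\qquad e_0=\dot u^2+|\na u|^2+u^2+\frac{n^2+|w|^2}2,\qquad w=\frac{\na D^{-2}\dot n}\al .
\]
For scattering we shall also assume, without any smallness, that
\EQ{\label{low}
(n_0,n_1)\in\dot H^{-\sigma}\times\dot H^{-1-\sigma}\quad\text{for some }\sigma>0.}
This condition is translation invariant and holds for all Schwartz data.

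Ozawa, Tsutaya and Tsutsumi \cite{OTT} established well-posedness in \eqref{data}; see \cite{OTT2} for scattering of small, smooth and decaying data. Guo, Nakanishi and Wang \cite{GNW1} proved scattering for small radial data in \eqref{data}. In \cite{GNW2} they classified all radial solutions below the ground state $(Q,Q^2)$, where $Q$ is the positive radial solution of $-\Delta Q+Q=Q^3$. Its energy is $E_Q=2\|Q\|_2^2$. For the related 3D Zakharov system, the non-radial results \cite{HPS,GLNW} need small data with weights or angular regularity; see the discussion in \cite{GN}. Bejenaru, Borges and Chan \cite{BBC} recently treated a resonant quadratic Schr\"odinger equation in 3D for small data without weights. For large non-radial data the closest work is that of Candy and Nakanishi \cite{CN} on the Zakharov system in 4D, where the dispersion is stronger.

We call a solution, bounded in the energy space for $t\in\R$, \emph{soliton-like with velocity $c\in\R^3$} if there is a curve $X(t)$ such that
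\EQ{\label{sol}
&\lim_{R\to\I}\limsup_{T\to\I}\frac1T\int_{-T}^T\int_{|x-X(t)|>R}e_0\,dxdt=0,\\
&\lim_{T\to\I}\frac1{T^2}\int_{-T}^T|X(t)-ct|\,dt=0,\qquad \lim_{T\to\I}\frac1T\int_0^T\|u(t)\|_4^4\,dt>0.}
Our main results are the following.

\begin{thm}\label{thm1}
Let $0<\al<1$, and let $(u,n)$ be a solution of \eqref{KGZ} which is bounded in the energy space for $t\ge0$. Then exactly one of the following holds.

(a) $\|u(t)\|_4\to0$ as $t\to\I$. In this case, if \eqref{low} holds, the solution scatters in the energy space as $t\to\I$.

(b) For some $t_k\to\I$ and $x_k\in\R^3$, the translates $(u,n)(t_k+\cdot,x_k+\cdot)$ converge weakly to a soliton-like solution with velocity $|c|\le\al$.
\end{thm}

\begin{thm}\label{thm2}
Let $0<\al\le1/15$, and let the data \eqref{data} satisfy $E<E_Q$.

(a) If $\|u_0\|_{H^1}^2\ge\|u_0\|_4^4$, the solution is global and $\|u(t)\|_4\to0$ as $t\to\pm\I$. If \eqref{low} holds, it scatters in the energy space as $t\to\pm\I$.

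(b) If $\|u_0\|_{H^1}^2<\|u_0\|_4^4$, the solution blows up in finite time.
\end{thm}

\begin{rem}
Part (b) of Theorem \ref{thm2} is not new: it is \cite[Theorem 1.1(b) and Remark 2]{GNW2}. The threshold $E_Q$ is sharp. The bound $1/15$ enters only in Lemma \ref{lem:var} and is not claimed to be optimal. It covers the physical regime, where $\al^2$ is of the order of the electron to ion mass ratio. We have not been able to remove \eqref{low} from the scattering statements.
\end{rem}

There are three difficulties. First, for $\al<1$ resonances occur at every sound frequency, and the Strichartz estimates cannot control them globally. In Section \ref{s:tri} we use the transversality of the three group velocities, in the spirit of \cite{BH,CH,BBC}. It fails for collinear triples, around which we use a Whitney decomposition as in \cite{TVV} and the summation argument of \cite{KT}.

Second, the collinear triples are $L^2$ critical at large scales. A solution with tiny $L^4$ norm can therefore still interact strongly, according to an infinite three-wave system; compare the large scale profiles in \cite{HP}. In Section \ref{s:model} we prove scattering for this system with arbitrary data, by a weighted version of the interaction functionals in \cite{Bo,PV}. This gives a theorem for solutions with small $L^4$ norm, whose role is that of the energy dispersed theorem in \cite{ST}.

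Third, there is no Lorentz invariance to fix the position of a soliton-like solution. As in \cite{CN}, supersonic motion is excluded by the positivity of the source $u^2$, and subsonic motion by a virial argument. The estimates in \cite{CN} are for dimension four or higher. We use instead an invariant measure with a logarithmic divergence in the first case, and an anisotropic inequality on tilted hyperplanes in the second. Virial identities transverse to the motion appear in \cite{P,IKN}.

\section{Transform of equation and resonances}

In this section we pass to a first order system and decompose its resonant set. Let $\fy=D^{-2}\dot n/\al\in\dot H^1$, so that $w=\na\fy$, $\dot n=-\al\na\cdot w$ and $\dot\fy=-\al(n-u^2)$. Then $\cU=\LR Du-i\dot u$ and $\cN=(n-iD\fy)/\sqrt2$ satisfy
\EQ{\label{first}
(\p_t-i\LR D)\cU=-inu,\qquad(\p_t-i\al D)\cN=-i\al Du^2/\sqrt2 .}
We write $F=(\cU,\cN)$, so $\|F\|_2^2=\int e_0$. The letter $H$ denotes $\LR D$, $\al D$ or their direct sum, and $f=e^{-itH}F$ is the profile.

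The norm $\|W\|_{V^p(I)}$ is the sum of the supremum and the $p$-variation of $e^{-itH}W(t)$ in $L^2$. A \emph{step wave} with $M$ steps is $W=\sum_{k\le M}1_{I_k}e^{itH}g_k$ with disjoint intervals $I_k$. Its \emph{size} is $\max\|g_k\|_2$, and $\|W\|_{\ell^q}:=(\sum\|g_k\|_2^q)^{1/q}$. We recall from \cite[Section 2]{HHK} that a right continuous $W$ with $\|W\|_{V^p}\le1$ can be written as
\EQ{\label{atom}
W=\sum_{j\ge0}W^j,\qquad W^j\text{ has }O(2^j)\text{ steps and size }O(2^{-j/p}).}
Thus estimates in $\ell^q$ extend to $V^p$ for $p<q$. By duality, the $V^p$ norm of a Duhamel integral is estimated by testing against step waves normalized in $\ell^{p'}$.

Let $W_0$ be a sound wave with $|\xi|\sim\la$, and let $W_1,W_2$ be Klein-Gordon waves with $\LR\xi\sim\mu_1,\mu_2$, where $\la,\mu_j$ are dyadic. Put
\[
K=2\max(\la^{-1},\mu_1,\mu_2),\qquad\cA=\min(\mu_1,\mu_2)\max(\mu_1,\mu_2)^{-1/6}.
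\]
We write $x\lea y$ for $x\le CK^Cy$. All constants may depend on $\al$, and $\de>0$ is a small constant which may change from line to line. We study
\[
\La_I=\int_I\int_{\R^3}\tilde W_0\tilde W_1\tilde W_2\,dxdt,\qquad\tilde W\in\{W,\bar W\},
\]
and denote its resonance function by $\Phi$. If $W_1,W_2$ are both conjugated or both not, then $|\Phi|\ges\max\mu_j$. The other cases reduce to $W_0\bar W_1W_2$, for which
\[
\xi_1=\xi_0+\xi_2,\qquad\Phi=\LR{\xi_1}-\LR{\xi_2}-\al|\xi_0| .
\]
Let $\al=\tanh a$. The collinear zeros of $\Phi$ are $\xi_j=r_j\om$, $\om\in S^2$, where
\EQ{\label{col}
r_1=\sinh\eta,\quad r_2=\sinh(2a-\eta),\quad r_0=2\cosh a\sinh(\eta-a),\quad\eta>a.}

\subsection{Plates}
Let $\te_0\gea1$ be a small dyadic number, fixed in Lemma \ref{lem:dec}. For dyadic $\te\le\te_0$, a \emph{plate} of size $\te$ is
\[
R=\{|\xi\cdot\om-r|\le10\te^2,\ |\xi\wedge\om|\le10\te\},
\]
where the axis $\om$ belongs to a maximal $\te/K^2$-separated subset of $S^2$, $r\in\te^2\Z$ and $|r|\les K$. For sound waves we also require $|r|\ges1/K$. Let $P_R$ be a smooth multiplier equal to $1$ on $R$ and supported in $2R$. The rescaling
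\EQ{\label{resc}
\xi\mapsto(r+\te^2\xi^1)\om+\te\xi'\quad(\xi'\perp\om),\qquad t\mapsto\te^{-2}t,\qquad W\mapsto\te^{-2}W}
preserves the $L^2$ norms and $\La$. Up to a constant, it turns the symbol of $H$ into
\EQ{\label{phase}
\phi(\xi)=-c\xi^1+b|\xi'|^2+O(K^C\te^2),}
with the same error for any fixed number of derivatives. Here $(c,b)=(-r/\LR r,1/(2\LR r))$ for Klein-Gordon waves and $(c,b)=(-\al\sgn r,\al/(2|r|))$ for sound waves. In particular, rescaled waves obey the dispersive estimate with rate $t^{-1}$ and the $L^4_{t,x}$ Strichartz estimate, with constants $\lea1$.

A \emph{packet} of $R$ at time $t_*$ is a free wave which at $t_*$ is a translate of $\te^{-2}$ times the kernel of $P_R$. Its $L^2$ norm is $\sim1$. We define the rescaled norms
\[
z_R(W;I)=\te^{-17/10}\|P_RW\|_{L^{20}(I\times\R^3)},\qquad Z_K(W;I)=\sup_Rz_R(W;I).
\]
We shall use the level set decomposition \cite[Lemma 5.1]{KT}:
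\EQ{\label{level}
g=\sum_{k\in\Z}g^k,\quad\|\hat g^k\|_\I\le c_k2^{-k/2},\quad|\operatorname{supp}\hat g^k|\le2^k,\quad\sum_kc_k^2\les\|g\|_2^2 .}

\begin{lem}\label{lem:Z}
Let $W=e^{itH}g$ with $\|g\|_2\le1$.

(a) $z_R(W;I)\lea\min\{\|P_Rg\|_2,(\te^2|I|)^{1/20},\sup_\psi|\LR{W,\psi}|^{4/5}\}$, where $\psi$ runs over the packets of $R$ at times in $I$.

(b) $z_R(e^{itH}g^k;\R)\lea c_k2^{-\frac25|k-j|}$ if $\te^4=2^j$, and $\sum_Rz_R(W;\R)^{20}\lea1$.

(c) If $\psi$ is a packet of a plate $R'$ of size $\te'$ at time $t_*$, then
\[
z_R(\psi;\R)\lea\Big(\frac{|2R\cap2R'|}{\sqrt{|R||R'|}}\Big)^{4/5},\qquad Z_K(\psi;I)\lea\LR{\te'^2\dist(t_*,I)}^{-2/5}.
\]

(d) $Z_K(W;[T,\I))\lea T^{-2/5}\|g\|_1$.
\end{lem}

\begin{proof}
Part (a) follows from Bernstein's inequality and interpolation between $L^4$ and $L^\I$, since $\LR{W,\psi}$ is a value of $\te^{-2}P_RW$.

Let $w_R(g)=\te^{-2}\|\hat g\|_{L^1(2R)}\ges|\LR{W,\psi}|$. Then $w_R(g^k)\les c_k2^{-|k-j|/2}$, which gives the first half of (b). A plate meets $\lea N^3$ plates of the same size whose axes make an angle $\les N\te$ with its own. If the angle is $\sim N\te$, the intersection has relative measure $\les1/N$. So the Gram matrix of the functions $\te^{-2}1_{2R}$ has rows in $\ell^4$, and it maps $\ell^{8/7}$ to $\ell^8$. Thus $\|w_R(g)\|_{\ell^8}\lea\|g\|_2$ for fixed $\te$. Interpolating, $\|w_R(g)\|_{\ell^{16}}\lea\sum_kc_k2^{-|k-j|/4}$, and we sum over $j$ to finish (b).

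For (c) and (d) we use (a), estimating the inner product both by $w_R$ and by the dispersive estimate. For instance in (d) it is $\lea\min(\te^2,\te^{-2}T^{-1})\|g\|_1$.
\end{proof}

\subsection{Decomposition of the interaction}

\begin{lem}\label{lem:dec}
We can write $\La=\sum_{\te\le\te_0}\La^\te$, where $\La^\te$ has a Fourier multiplier with values in $[0,1]$ supported in $|\Phi|\lea\te^2$. Further $\La^\te=\sum_S\La^S$, where each \emph{cell} $S=(S_0,S_1,S_2)$ consists of boxes $S_j$ contained in plates $R_j(S)$ of size $\te$. The form $\La^S$ is a superposition, of total weight $\lea1$, of the forms $\La$ applied to space translates of $P_{S_j}W_j$. The following properties hold.

(a) Each plate occurs in $\lea1$ cells. For fixed $\te$, each of the families $R_0(S)$ and $R_1(S)$ has overlap $\lea1$.

(b) If $\te<\te_0$, then after the rescaling \eqref{resc} around a triple \eqref{col}, the $S_j$ lie in $|\xi|\lea1$ and the speeds in \eqref{phase} satisfy $|c_i-c_j|\gea1$ for $i\ne j$.

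(c) After this rescaling (and without rescaling if $\te=\te_0$), the $S_j$ are cubes whose side is $K^{-C}$ with $C$ as large as we wish. Either $|\Phi|\gea1$ on $S$, or the group velocities $v_j$ span a triangle of area $\gea1$ whose unit normal $\mathbf e$ satisfies $|\LR{\na^2\phi_j\mathbf e,\mathbf e}|\gea1$ for $j=0,1,2$.
\end{lem}

\begin{proof}
For the non-resonant signs take $\La=\La^{\te_0}$. Otherwise let $\om=\xi_0/|\xi_0|$ and $d=(\Phi^2+|\xi_1\wedge\om|^4)^{1/4}$. We localize smoothly to $d\sim\te$ for $\te<\te_0$, and to $d\ges\te_0$ for $\te=\te_0$. The last region is simply cut into $\lea1$ small cells.

Let $\te<\te_0$ and $r=\xi_1\cdot\om$. Then $\Phi=\LR r-\LR{r-|\xi_0|}-\al|\xi_0|+O(\te^2)$, and the $r$-derivative of the main term is $\gea1$. So $r$ is within $K^C\te^2$ of the value $r_1$ given by \eqref{col} with $r_0=|\xi_0|$. Since $\eta-a\gea1$, the speeds $\tanh(2a-\eta)<\al<\tanh\eta$ are separated. We take $\te_0$ so small that the errors in \eqref{phase} are negligible compared with these gaps and with $b$.

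Thus the plate of $\xi_0$ determines the other two, up to $\lea1$ choices. Conversely, by \eqref{col}, the axis and center of any of the three plates determine the triple. Since $r_0,r_1\gea1$, each of the points $\xi_0,\xi_1$ determines the axis within $K^C\te$. This gives (a) and (b). We cut the rescaled region into small cubes and expand the multiplier in a Fourier series on each cell.

If $|\Phi|\ll\te^2$ on a cell, then $|\xi_1\wedge\om|\ges\te$. In the original variables,
\[
\LR{\xi_1}\LR{\xi_2}|(v_1-v_0)\wedge(v_2-v_0)|=|\xi_1\wedge\om|\big(|\xi_0|-\al(\LR{\xi_1}-\LR{\xi_2})\big)\ges\te\la .
\]
The normal is orthogonal to all $\xi_j$, so the Hessians take the values $\al/|\xi_0|$ and $1/\LR{\xi_j}$ on it. The rescaling multiplies transverse velocities by $1/\te$, and (c) follows.
\end{proof}

The plates $R_2(S)$ have unbounded overlap near $\xi_2=0$. They will be summed by Lemma \ref{lem:Z}(b).

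\section{Trilinear estimates and nonlinear estimates}\label{s:tri}

The aim of this section is the following global estimate, together with its consequences for \eqref{first}.

\begin{prop}\label{prop:tri}
(a) For every $\e>0$ there is $q>2$ such that
\[|\La_I|\les_\e K^\e\cA\,\|W_0\|_{\ell^q}\|W_1\|_{\ell^q}\|W_2\|_{\ell^q}.\]

(b) Let $\|W_j\|_{V^2(I)}\le1$ for all $j$, and let $W_i$ be free. Then for any family $\mathcal F$ of cells,
\[\Big|\sum_{S\in\mathcal F}\La_I^S\Big|\lea\sup_{S\in\mathcal F}z_{R_i(S)}(W_i;I)^\de .\]
\end{prop}

Let $\{i,j,l\}=\{0,1,2\}$. If $W_i,W_j$ are free, let $B_I\in L^2$ represent $\La_I$ as a functional of the free wave $W_l$, and define $B^\te_I$, $B_I^S$ likewise. We write $J\sim J'$ for dyadic intervals of equal length which are not adjacent but have adjacent parents. For any dyadic $T_0$,
\EQ{\label{whit}
\|B_I\|_2^2\les\sum_{|J|=T_0}\|B_{I\cap J}\|_2^2+\sum_{T\ge T_0}\ \sum_{J\sim J',\,|J|=T}|\LR{B_{I\cap J},B_{I\cap J'}}| .}
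Below, $(I_k)$ is any disjoint family of subintervals of $I$. At most one of them meets both $J$ and $J'$.

\subsection{A single cell}

\begin{lem}\label{lem:cell}
Let $a_j=\|P_{R_j(S)}W_j\|_2$ and $z_j=z_{R_j(S)}(W_j;I)$. For some $p<2$,
\[\Big(\sum_k\|B^S_{I_k}\|_2^p\Big)^{1/p}\lea(a_ia_j)^{1-\de}(z_iz_j)^\de .\]
\end{lem}

\begin{proof}
We rescale, localize the waves to the cubes and normalize $a_i=a_j=1$.

(1) We first show that, with $p_0=39/20$,
\EQ{\label{bil}
\|W_iW_j\|_{L^{p_0}(I\times\R^3)}\lea(z_iz_j)^\de .}
By H\"older's inequality it suffices to bound the product in $L^{p}$ for some $p<p_0$. One factor, say $W_i$, is a Klein-Gordon wave. If $\te=\te_0$ we use $W_i\in L^{10/3}$ and $W_j\in L^4$. Otherwise the kernel $G$ of its localized propagator satisfies
\[
|G|\lea\LR t^{-1}\big\langle(x^1-c_it)/\LR{\te^2t}\big\rangle^{-2},\qquad|G|\lea\te^{-1}|t|^{-3/2},
\]
by \eqref{phase} and by the Klein-Gordon dispersive estimate. By Plancherel and Lemma \ref{lem:dec}(b), the $L^2$ norm of $W_j$ on each hyperplane $x^1-c_it=\text{const}$ is $\lea1$. Hence
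\[
(1_{\LR t\sim T}|G|)*|W_j|^2\lea\min(T^{-1}+\te^2,\te^{-1}T^{-1/2})\les T^{-1/3}.
\]
Also $\|1_{\LR t\sim T}G\|_{L^1}\lea T^3$. By $TT^*$ and Schur's test,
\[
\iint_{|W_j|\ge y}|W_i|^2\lea\sum_T\min(T^3,y^{-2}T^{-1/3})\les y^{-9/5}.
\]
So the set $\{|W_i|\sim x,|W_j|\sim y\}$ has measure $\lea\min(x^{-2}y^{-9/5},y^{-4})\le(xy)^{-40/21}$. Since $x,y\lea1$, \eqref{bil} follows. Bernstein's inequality gives in addition
\EQ{\label{holder}
\|B_J\|_2\lea|J|^{1/p_0'}\|W_iW_j\|_{L^{p_0}(J\times\R^3)}.}

(2) Suppose $|\Phi|\gea1$. Then $B_{I_k}$ is the increment over $I_k$ of the profile of the bilinear expression with multiplier $\pm i/\Phi$. By \eqref{bil} this profile has norm $\lea(z_iz_j)^\de$ in $W^{1,p_0}(I;L^2)$. We conclude by the Sobolev embedding if $|I_k|\ge1$, and by \eqref{holder} if $|I_k|<1$.

(3) In the remaining case we claim that
\EQ{\label{tail}
\sum_k\sum_{J\sim J',\,|J|=T}|\LR{B_{I_k\cap J},B_{I_k\cap J'}}|\lea T^{-1/3}.}
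By \eqref{holder} the same numbers have $\ell^{p_0/2}$ norm $\lea T(z_iz_j)^{2\de}$. Interpolating and using \eqref{whit} with $T_0=1$, we then obtain the lemma for $p$ close to $2$.

To prove \eqref{tail} we may assume that $T$ exceeds a large power of $K$. Fix $J\sim J'$, take any $t_J\in J$ as the time origin, and rename $(i,j,l)$ as $(1,2,3)$. Absorbing conjugations into the phases, we have $\xi_3=\xi_1+\xi_2$. Expand $W_1,W_2$ and the inner product in tight frames of wave packets indexed by $\mathbf j=(y_j,\xi_j)$, on lattices of spacings $\sim T^{1/2}$ and $T^{-1/2}$, with Fourier supports of diameter $\sim T^{-1/2}$. Let $g_{\mathbf1},h_{\mathbf2}$ be the coefficients of $W_1,W_2$, and let $\chi_j=\LR{T^{-1/2}(x-y_j-tv_j(\xi_j))}^{-100}$. Three wave packets interact only if $\xi_3=\xi_1+\xi_2+O(T^{-1/2})$. One integration by parts in $t$ bounds their integral over any subinterval of $J$ by
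\[
K^CT^{-9/4}\LR{T^{1/2}\Phi}^{-1}\int_J\int\chi_1\chi_2\chi_3\,dxdt .
\]
The inner product is a sum over $\mathbf1,\mathbf2,\mathbf3,\mathbf1',\mathbf2'$, with primes referring to $J'$. We use $2|g_{\mathbf1}h_{\mathbf2}g_{\mathbf1'}h_{\mathbf2'}|\le|g_{\mathbf1}h_{\mathbf2'}|^2+|g_{\mathbf1'}h_{\mathbf2}|^2$. The two terms are symmetric, so we fix $\mathbf1,\mathbf2'$. The sum over all other indices is
\EQ{\label{row}
\lea T^{-3/2}\sum_{\xi_3}\LR{T^{1/2}\Phi}^{-1}\LR{T^{1/2}\Phi'}^{-1}\int_J\int_{J'}\LR{T^{-1/2}Y}^{-50}dt'dt,}
where $\Phi,\Phi'$ are now functions of $\xi_3$ and, with $v_2=v_2(\xi_2')$,
\[Y=y_1-y_2'+t(v_1-v_2)+(t-t')(v_2-v_3(\xi_3)).\]
Let $\Theta(\xi_3)$ be the polar angle of the projection of $v_2-v_3(\xi_3)$ to the plane $(v_1-v_2)^\perp$. Since $|t-t'|\sim T$ and the triangle is non-degenerate, the double integral is
\[\lea T\LR{T^{1/2}(\Theta-\Theta_0)}^{-10}\LR{(y_1-y_2')/T}^{-10}\]
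for some $\Theta_0$ independent of $\xi_3$. Up to errors of the order of the side of the cubes, $\na\Phi$ and $\na\Phi'$ are two sides of the triangle, and $|\p_{\mathbf e}\Theta|\gea|\LR{\na^2\phi_3\mathbf e,\mathbf e}|\gea1$. So $(\Phi,\Phi',\Theta)$ are bi-Lipschitz coordinates on the cube, and \eqref{row} is $\lea T^{-1/2}(\log T)^2\LR{(y_1-y_2')/T}^{-10}$. Therefore
\[
|\LR{B_{I_k\cap J},B_{I_k\cap J'}}|\lea T^{-1/3}\iint\LR{(x-y)/T}^{-10}|W_1(t_J,x)W_2(t_J,y)|^2dxdy .
\]
Let $\mathbf v$ be the direction of $v_1-v_2$ at the center of the cell. By Plancherel, the free wave $W_1(t,x)W_2(t,y)$ has $L^2$ norm $\lea1$ on each hyperplane $(x-y)\cdot\mathbf v=\text{const}$ in $\R^{1+6}$. Averaging over $t_J\in J$ and summing over $J$ gives \eqref{tail}.
\end{proof}

\subsection{A single scale}

\begin{lem}\label{lem:scale}
Let $Z_j=\sup_Sz_{R_j(S)}(W_j;I)$, the supremum being over the cells of size $\te$. For free waves of norm $\le1$ and some $p<2$,
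\EQ{\label{free}
|\La^\te_I|\lea\min_jZ_j^\de,\qquad\sum_k\|B^\te_{I_k}\|_2^p\lea1 .}
For step waves of size $\le1$ with $M_j$ steps, $|\La_I^\te|\lea(M_0M_1M_2)^{1/2-\de}$. The same holds for any subfamily of the cells.
\end{lem}

\begin{proof}
As sequences indexed by $S$, we have $a_0,a_1\in\ell^2$ and $z_2\in\ell^{20}$. For $\de'\ll\de$, Lemma \ref{lem:cell} gives $|\La_I^S|\lea a_1a_0^{1-\de'}z_0^{\de'}z_2^\de$, and the same with $0,1$ exchanged. H\"older's inequality then yields the first estimate.

For the second, let $W_l$ be a step wave and take $q>2$ close to $2$. If $l=2$, we sum $|\La^S|\lea a_0a_1\|W_2\|_{\ell^q}$. If $l=1$, we sum $|\La^S|\lea a_0z_2^\de\|P_{R_1}W_1\|_{\ell^q}$, using $\frac12+\frac\de{20}+\frac1q\ge1$. The case $l=0$ is the same.

Finally let $M_i\le M_j\le M_l$. Divide $I$ into $O(M_j)$ intervals $I_k$ on which $W_i,W_j$ are free, and let $W_l$ have $N_k$ steps on $I_k$. Put $\zeta_k=Z_K(W_i;I_k)$. By \eqref{free}, $|\La^\te_{I_k}|\lea\min(N_k^{1/p'},N_k\zeta_k^\de)$. This is at most $N_k^{1/2-\de_1}\zeta_k^{20\de_2}$ for some $0<\de_2\le\de_1$. Since $\sum N_k\les M_l$ and $\sum\zeta_k^{20}\lea M_i$, H\"older's inequality gives $|\La^\te_I|\lea M_l^{1/2-\de_1}M_j^{1/2+\de_1-\de_2}M_i^{\de_2}$, which suffices.
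\end{proof}

Next we remove the loss $K^C$, at the price of the gain in $M_j$.

\begin{lem}\label{lem:log}
For step waves of size $\le1$ with $M_j$ steps, $|\La_I^\te|\les\cA\log K\,(M_0M_1M_2)^{1/2}$.
\end{lem}

\begin{proof}
By the same subdivision it suffices to prove, for free inputs of norm $1$, that
\EQ{\label{V2}\sum_k\|B_{I_k}^\te\|_2^2\les(\cA\log K)^2.}
Write $B^\te_I=\int_I\varrho\,dt$. The time frequency of $\varrho$ is $\pm\Phi$.

(1) We claim that the part of $\varrho$ with $|\Phi|\le\nu$ has $L^2_{t,x}$ norm $\les\cA\nu^{1/2}$. Taking absolute values on the Fourier side, we may drop the multiplier.

First, the product of the inputs, projected to the output frequency, has $L^2_{t,x}$ norm $\les\cA\la^{1/2}$. If $\mu_1\sim\mu_2\sim\mu$, this follows from $\|W_j\|_{L^4L^3}\les\mu^{5/12}$ and Bernstein's inequality for $l=0$, and from the $L^4_{t,x}$ estimates for $l\ne0$. If for instance $\mu_2\ll\mu_1\sim\la$, we use $\|W_2\|_{L^2L^\I}\les\mu_2^{4/3}$ for $l\ne2$. For $l=2$ we localize the inputs to cubes of side $\mu_2$. Their speeds differ by $\ges1$, so the usual bilinear $L^2$ estimate gives the bound $\mu_2$.

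This settles $\nu\ges\la$. If $\nu\ll\la$, only $W_0\bar W_1W_2$ with $\mu_1\sim\mu_2\sim\mu$ contributes, and we may restrict $\xi_1,\xi_2$ to a cube of side $C\la$. It suffices to bound the trilinear form with kernel $\boldsymbol\de(\Phi-\nu)$, $|\nu|\ll\la$, by $\mu^{1/2}$, where $\boldsymbol\de$ is the Dirac measure. By the Cauchy-Schwarz inequality for fixed $\xi_0$, the square of its norm is at most
\[
\sup_{|\xi-\eta|\les\la}\int_{|\xi_0|\sim\la}\boldsymbol\de(\LR\xi-\LR{\xi-\xi_0}-\tilde\al r)\,\boldsymbol\de(\LR{\eta+\xi_0}-\LR\eta-\tilde\al r)\,d\xi_0,
\]
where $\xi_0=r\om$ and $\tilde\al=\al+\nu/r$. Squaring the two relations and taking their difference and sum, we see that the integral is $\les\mu^2\iint\boldsymbol\de(g_1)\boldsymbol\de(g_2)\,drd\om$, with
\[
g_1=r(1-\tilde\al^2)+\tilde\al(\LR\xi-\LR\eta)-(\xi-\eta)\cdot\om,\qquad g_2=(\xi+\eta)\cdot\om-\tilde\al(\LR\xi+\LR\eta).
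\]
We cut off $\nu/r$ smoothly outside $r\sim\la$. Then $\p_rg_1\sim1$, and $g_1=0$ defines $r(\om)$ with $r/\la$ bounded in $C^2$. If $g_2$ vanishes somewhere, then $|\xi+\eta|\sim\mu$, and $g_2/|\xi+\eta|$ is $C^2$-close to a height function on $S^2$ plus a constant. Its only critical points are then a non-degenerate maximum and minimum. So $\int\boldsymbol\de(g_2)d\om\les1/\mu$, and the claim is proved.

(2) Let $T_0=K^{C_1}\te^{-2}$ with $C_1$ large, and suppose that all $|I_k|\le T_0$. The frequencies $|\Phi|\le1/T_0$ contribute $O(\cA)$ to the $\ell^2$ norm, by (1) and the Cauchy-Schwarz inequality in $t$. There remain $O(\log K)$ dyadic pieces. Each contributes $O(\cA)$, since the $2$-variation of its primitive $g$ is $\les(\|g\|_{L^2}\|g'\|_{L^2})^{1/2}$.

(3) It remains to bound the second term of \eqref{whit}. Let $J,J'$ be at distance $\ges T$. By \eqref{free} and Lemma \ref{lem:Z}(a), $|\LR{B^\te_J,B^\te_{J'}}|\lea\sup_\psi|\LR{B_J^\te,\psi(0)}|^\de$, where $\psi$ runs over packets of size $\te$ at times in $J'$. By \eqref{free} again and Lemma \ref{lem:Z}(c), this is $\lea(\te^2T)^{-\de}$. For fixed $T$ these inner products also have $\ell^{p/2}$ norm $\lea1$. As $p<2$, their sum is $\lea(\te^2T)^{-\de}$. The sum over $T\ge T_0$ is $\les K^{-2}\le\cA^2$ for large $C_1$.
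\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tri}]
Suppose that all steps of $W_i$ are level sets as in \eqref{level}, with index $k_i$ and constant $1$. Let $\te^4=2^j$ and $M=M_0M_1M_2$. By \eqref{free} and Lemma \ref{lem:Z}(b), $|\La^\te|\lea M\prod_i2^{-\de|k_i-j|}$. We take a geometric mean with the bounds of Lemmas \ref{lem:scale} and \ref{lem:log}, giving most of the weight to the last, and get
\[|\La^\te|\les K^\e\cA\prod_iM_i^{1/2-\de_\e}2^{-\de_\e|k_i-j|}.\]
Take $q\in(2,3]$ with $1/q>1/2-\de_\e$. For general step waves, decompose each step by \eqref{level} and sort the pieces of index $k$ by the dyadic size of $c_k$. Summing over the sizes,
\[|\La^\te|\les K^\e\cA\prod_i\sum_k2^{-\de_\e|k-j|}d_{i,k},\]
where $d_{i,k}$ is the $\ell^q$ norm of $c_k$ over the steps of $W_i$. Since $\|d_{i,\cdot}\|_{\ell^q}\les\|W_i\|_{\ell^q}$, the sum over $j$ gives (a).

Without Lemma \ref{lem:log}, the same argument applies to any $\mathcal F$, with constant $K^C$. For three free waves it gives $\sum_\te|\La^\te|^{2/3}\lea1$, and together with \eqref{free} this proves (b) in that case. If the other two waves have $M$ steps, we get this bound multiplied by $M$. Interpolating with the $\ell^q$ estimate and using \eqref{atom}, we obtain (b).
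\end{proof}

\subsection{Nonlinear terms}
We measure the strength of a potential $N$ by
\[
m_\la(N;I)=\sup\Big|\int_{I'}\int(P_\la N)(\LR D^{-1}\tilde W_1)\tilde W_2\,dxdt\Big|,
\]
where the supremum is over subintervals $I'\subset I$, signs, and $\|W_j\|_{V^2(I')}\le1$. Summing Proposition \ref{prop:tri}(a) over $\mu_1,\mu_2$ gives, for small $\e>0$,
\EQ{\label{nl}
m_\la(N;I)&\les_\e\min(\la^{-\e},\la^{-1/7})\|P_\la N\|_{V^2(I)},\\
\Big\|P_\la\int_{t_0}^te^{i(t-s)\al D}Du^2ds\Big\|_{V^2(I)}&\les_\e\min(\la^{1-\e},\la^{-1/7})\|\cU\|_{V^2(I)}^2 .}
In both sums the terms with $\max\mu_j\ge\mu$ contribute $\les\LR{\la^{-\e}}\mu^{-1/7}$. We also have the trivial bound
\EQ{\label{triv}m_\la(N;I)\les\la^{3/2}|I|\,\|N\|_{L^\I L^2}.}
These estimates give, by contraction in $V^2$, the local theory of \cite{OTT}, with existence time depending only on $\|F\|_2$. We use its usual consequences. The flow is weakly continuous, solutions are limits of smooth ones with compact support in $x$, and the propagation speed of $(u,n,\fy)$ is at most $1$. In particular, for any $\e>0$ there is $R$ such that
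\EQ{\label{ext}
\text{in }|x|>R+|t|\text{ the solution agrees with a global solution of norm}\le\e .}

\subsection{Low frequency sound}
A free sound wave of very low frequency can be a strong potential only on few intervals. It is essential that the exponent $\de_0$ below is independent of $\e$.

\begin{lem}\label{lem:div}
There is $\de_0>0$ such that for $\la\ll1$, any free $N$ and any disjoint $I_1,\dots,I_M$,
\[\sum_km_\la(N;I_k)\les_\e\la^{-\e}M^{1-\de_0}\|N\|_2 .\]
\end{lem}

\begin{proof}
Here $\mu_1\sim\mu_2\sim\mu$. Let $G=e^{it\al D}P_\la\boldsymbol\de$. We shall show that for free $W_1,W_2$ of norm $1$ and any interval $I\subset\{|t|\ge T\}$,
\EQ{\label{point}|\La_I(G,W_1,W_2)|\les\mu^C/T .}
Suppose this is known, and let $W_1,W_2$ be free of norm $\le1$ on each of $M'$ disjoint intervals $J_k$. Then \eqref{point} is a pointwise bound for $e^{it\al D}B_{J_l}$, so
\[|\LR{B_{J_k},B_{J_l}}|\les\mu^C|J_k|/\dist(J_k,J_l).\]
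Among the intervals at least as long as $J_k$, the $j$-th on either side is at distance $\ge(j-1)|J_k|$. Using Proposition \ref{prop:tri}(a) for the nearest ones, we get $\|\sum_kB_{J_k}\|_2^2\les\la^{-\e}\mu^CM'\log(2M')$.

Now decompose the test waves on each $I_k$ by \eqref{atom}. The total contribution of the indices $(\mu,j,j')$ is bounded by both
\[\la^{-\e}\mu^CM^{2/3}(1+j+j')\quad\text{and}\quad\la^{-\e}\mu^{-1/7}M2^{-\de_\e(j+j')}.\]
A geometric mean with a small fixed weight on the first bound is summable and proves the lemma.

We prove \eqref{point}, allowing all constants to depend polynomially on $\mu$. We may assume $I\subset[T,2T]$. Since $|G|\les\la^2/T$, we may also assume $T\ge\la^{-2}$. Up to an error $O(T^{-2})$ in $L^\I$,
\[
G=T^{-1}\chi(x/T)\,\la^2g(\la\rho),\qquad\rho=|x|-\al t,
\]
where $\chi\in C_c^\I(\R^3\setminus0)$ and $\hat g\in C_c^\I$. Localize $W_1,W_2$ to cubes of side $\ka\la$, where $\ka\ll\ka_1\ll\mu^{-C}$. Let $V_j$ be the group velocities at their centers, and put
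\[\mathcal D_j=\p_t+V_j\cdot\na,\qquad y_j=\mathcal D_j\rho=V_j\cdot x/|x|-\al .\]
We use the following trace bound. If the velocities of $W$ are within $1/(2L)$ of $V$, and $t(x)$ is $L$-Lipschitz with $L\ka\la\les1$, then $\int|W(t(x),x+t(x)V)|^2dx\les1$. Indeed, by non-stationary phase the kernel of $TT^*$ is $O((\ka\la)^3\LR{\ka\la(x-x')}^{-4})$.

Consider $h=\bar W_1W_2$. We split $G$ smoothly into a part where $|y_1|,|y_2|\ge\ka_1\la$, and two parts where $|y_j|\le2\ka_1\la$ for $j=1$ or $2$. The set $\{\rho\le s\}$ is convex. So the portion of its boundary where $|y_j|\ge\ka_1\la$ lies on two graphs as above, with $V=V_j$ and $L=1/(\ka_1\la)$. Hence $|W_j|^2$ has integral $\les1/\la$ over it. The first part therefore contributes $\les(\la^2/T)\la^{-1}\la^{-1}$.

On the part where $|y_j|\le2\ka_1\la$, drop the index $j$. By convexity of $\LR\xi$, the frequency of $h$ in the direction $\mathcal D$ is $\sim\la^2$. So $\mathcal D^{-1}$ acts on $h$ as a superposition of translations of total weight $O(\la^{-2})$. For $|\tau|\les\la$ we have
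\[
e^{i\tau\rho}h=\mathcal D\Big(e^{i\tau\rho}\sum_{k\ge0}(-i\tau y)^k\mathcal D^{-k-1}h\Big)-e^{i\tau\rho}\sum_{k\ge0}\mathcal D[(-i\tau y)^k]\,\mathcal D^{-k-1}h,
\]
and the series converge geometrically. We expand $g$ in plane waves and integrate by parts. The boundary terms are $O(1/T)$. The rest is bounded by the supremum, over space-time translates of $h$, of
\[
\frac1T\int_T^{2T}\int_{|x|\sim T,\ |y|\le2\ka_1\la}\Big(\frac1T+\frac{\mathcal Dy}\la\Big)|h|\,dxdt .
\]
Here $0\le|x|\mathcal Dy=|V|^2-\al^2+O(\la)$. If $|V|^2-\al^2\les\la$ we are done. Otherwise the level sets of $y$ are circular cones around $V$, which are graphs with $L\ll\la^{-1/2}$. The trace bound applies to both $W_1$ and $W_2$, and the coarea formula gives $O(1/T)$.

For $h=W_1W_2$ or its conjugate, the time frequency is $\ge2$. The same integration by parts then works with $\mathcal D=\p_t$ and without splitting.
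\end{proof}

\section{The three-wave system}\label{s:model}

In this section we prove large data scattering for the system which governs the collinear resonances. The unknowns are $A_j(t,s,x')$, $(s,x')\in\R\times\R^2$, where $j$ runs over a countable set. A set of triples of indices is given, each index belonging to at most two, and
\EQ{\label{3w}
(\p_t+c_j\p_s+ib_j\Delta_{x'})A_j=N_j:=\sum_{\text{triples }\{j,k,l\}}\ga_{jkl}\tilde A_k\tilde A_l .}
We assume that $|c_j|\le1$, $b_j>0$, and:

(i) the three speeds in each triple are separated by a fixed constant;

(ii) there are summable weights $\varpi_j>0$, comparable within each triple, such that $|\ga_{jkl}|(b_kb_l)^{-1/4}\les\varpi_j^{3/2}$;

(iii) the terms of each triple cancel in $\sum_j\operatorname{Re}(\bar A_jN_j)$.

\begin{prop}\label{prop:3w}
Let $A\in L^\I(I;\ell^2L^2)$ solve \eqref{3w} on an open interval $I$. Suppose that for some $p<2$ we have $\sup_j\|A_j\|_{V^p}<\I$ on compact subintervals, where $V^p$ refers to the linear flows in \eqref{3w}. Then $\mathsf m=\sum\|A_j(t)\|_2^2$ is constant, and the profile of $A$ converges in $\ell^2L^2$ at both ends of $I$.
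\end{prop}

\begin{proof}
We work on a compact subinterval and prove bounds independent of it. Put $\mathcal D_j=\p_t+c_j\p_s$, $\rho_j=\|A_j\|_{L^2_{x'}}^2$ and $a_j=b_j^{1/4}\|A_j\|_{L^4_{x'}}$. Let $L^2_jL^q$ denote the $L^q$ norm along the lines $s-c_jt=y$, followed by the $L^2$ norm in $y$. For an open set $\Om$ in the $(t,s)$ plane let
\[
\mathcal S(\Om)^2=\sum_j\varpi_j\|1_\Om a_j\|_{L^2_jL^4}^2,\qquad\cJ(\Om)=\sum_j\iint_\Om|\mathcal D_j\rho_j| .
\]
By \eqref{atom} and the 2D Strichartz estimate, $\mathcal S$ is finite. By (i) and the Cauchy-Schwarz inequality, $\|gh\|_{L^2_jL^1}\les\|g\|_{L^2_kL^\I}\|h\|_{L^2_lL^2}$ for any triple. Interpolating with the symmetric bound,
\EQ{\label{LW}\|a_ka_l1_\Om\|_{L^2_jL^1}\les\|1_\Om a_k\|_{L^2_kL^4}\|1_\Om a_l\|_{L^2_lL^4}.}
Let $\mathcal I(\Om)=\sum_j\varpi_j\int\sum\rho_j\,dy$, where the inner sum is over the points at which the line $s-c_jt=y$ enters $\Om$. We apply the 2D Strichartz estimate on each segment of such a line in $\Om$, and sum in $\ell^2$ over the segments. By (ii) and \eqref{LW},
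\EQ{\label{small}\mathcal S^2\les\mathcal I+\mathcal S^4,\qquad\cJ\les(\mathcal I+\mathcal S^4)^{1/2}\mathcal S^2 .}
In particular $\cJ$ is finite, and (iii) gives $\sum\mathcal D_j\rho_j=0$. So $\mathsf m$ is conserved.

We now slice the plane by the mass lying to the right,
\[\psi(t,s)=\int_s^\I\sum_j\rho_j\,ds'\in[0,\mathsf m],\qquad\mathcal D_j\psi=\sum_i(c_i-c_j)\rho_i .\]
Let $\Gamma(\ell)$ be defined like $\mathcal I$, with the inner sum over the points where $\psi=\ell$. By the area formula on each line, for $h\ge0$,
\[\int h(\ell)\Gamma(\ell)d\ell=\sum_j\varpi_j\iint h(\psi)\rho_j|\mathcal D_j\psi|\le\iint h(\psi)\sum_{i,j}\varpi_j|c_i-c_j|\rho_i\rho_j .\]
The bounded numbers $\be_j=\sum_i\varpi_i\sgn(c_j-c_i)$ satisfy $(\be_i-\be_j)(c_i-c_j)\ge(\varpi_i+\varpi_j)|c_i-c_j|$. For a decreasing Lipschitz function $\chi$ we have
\[
\frac d{dt}\int\chi(\psi)\sum_j\be_j\rho_j=\frac12\int|\chi'(\psi)|\sum_{i,j}(\be_i-\be_j)(c_i-c_j)\rho_i\rho_j+\int\chi(\psi)\sum_j\be_j\mathcal D_j\rho_j .
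\]
Write $\cJ(\ell)=\cJ(\{\psi<\ell\})$. It is continuous in $\ell$, because $\rho_j=0$ almost everywhere on each level set of $\psi$. Letting $\chi$ tend to $1_{(-\I,\ell]}$, we obtain for almost every $\ell$
\EQ{\label{flux}\Gamma(\ell)\les\mathsf m+\cJ(\ell).}

Take two such values with $0<\ell_2-\ell_1\le\e$, where $\e$ is small. The slab $\{\ell_1<\psi<\ell_2\}$ carries mass at most $\e$ at each time. Divide time into at most $1+(\Gamma(\ell_1)+\Gamma(\ell_2))/\e$ intervals, whose interiors each contribute at most $\e$ to $\Gamma(\ell_1)+\Gamma(\ell_2)$. On each resulting piece of the slab $\mathcal I\les\e$. So \eqref{small} and continuity in time give $\mathcal S^2\les\e$ and $\cJ\les\e^{3/2}$ there. Summing and using \eqref{flux},
\[\cJ(\ell_2)-\cJ(\ell_1)\les\e^{1/2}(\e+\mathsf m+\cJ(\ell_2)).\]
For small $\e$ this yields $\cJ(\ell_2)\le2\cJ(\ell_1)+1+\mathsf m$. After $O(1+\mathsf m/\e)$ steps, $\cJ$ and $\Gamma$ are bounded in terms of $\mathsf m$. So are the number of pieces and the total $\mathcal S$. By \eqref{LW}, $\sum_j\|N_j\|_{L^2_jL^1L^2_{x'}}^2$ is finite on all of $I$, and the profile converges.
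\end{proof}

\section{Solutions with small $L^4$ norm}

In this section we estimate solutions with $\|F(t)\|_2\le E_*$ and $\|u(t)\|_4$ small. Fix a small $\ga>0$. Constants may now depend on $E_*$ and $\ga$, but the exponents $C_0,\de_0,\de_1$ below do not.

Let $\ka_\la=c_0\min(\la,\la^{-1})^\ga$ with $c_0=c_0(\ga)$ small. We call $I$ \emph{good} if $m_\la(\cN;I)\le\ka_\la$ for all $\la$. On a good interval the first equation of \eqref{first} gives $\|\cU\|_{V^2}\les1$, and then \eqref{nl} gives $\|\cN\|_{V^2}\les1$. A unit interval is a union of $O(1)$ good ones.

On good intervals the contributions to \eqref{first} of very small $\la$ and of very large frequencies are uniformly small. Hence Proposition \ref{prop:tri}(b) has the following two consequences. First, for sequences of good intervals $[t,t']$ and bounded free waves $\psi$,
\EQ{\label{inact}
Z_K(\psi;[t,t'])\to0\text{ for every }K\quad\Longrightarrow\quad\LR{f(t')-f(t),\psi(0)}\to0 .}
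Second, by Lemma \ref{lem:Z}(d), there is $\de_1>0$ such that for good $I\subset[T,\I)$,
\EQ{\label{decay}
\Big|\int_I\LR{Du^2,e^{it\al D}P_\la g}dt\Big|\les(\la+\la^{-1})^CT^{-\de_1}\|g\|_1 .}

For $I=[t_0,t_1]$, let $\la_*(I)$ be the least dyadic $\la\le1$ with
\[m_\la(e^{i(t-t_0)\al D}\cN(t_0);I)\ge\ka_\la/2,\]
and let $\la_*(I)=1$ if there is none. By \eqref{triv}, $\la_*(I)\ges\LR{|I|}^{-1}$.

\begin{prop}\label{prop:disp}
There is $\e_1=\e_1(E_*,\ga)>0$ such that if $\|u(t)\|_4\le\e_1$ on a compact interval $I$, then $I$ is a union of $\les\la_*(I)^{-C_0\ga}$ good intervals.
\end{prop}

\begin{proof}
Divide $I$ from the left into maximal good intervals $I_1,\dots,I_M$. On each but the last, $m_\la=\ka_\la$ for some $\la=\la_k$, and $\la_k\les1$ by \eqref{nl}.

(1) \emph{Low frequencies.} Fix a small $\la$ and collect the intervals into consecutive groups of $\lceil\la^{-1/2}\rceil$. By \eqref{nl}, on each interval of a group $P_\la\cN$ is within $O(\la^{1/2-\ga})$ in $V^2$ of its free evolution from the start of the group. If $\la_k=\la$, this free wave therefore has $m_\la\ge\ka_\la/2$ on $I_k$. By Lemma \ref{lem:div} this happens $\les\la^{-C_0\ga}$ times per group, with $C_0=2/\de_0$. It does not happen in the first group if $\la<\la_*$. Hence for a small constant $\la_0$,
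\[
\#\{k:\la_k<\la_0\}\le C\la_*^{-C_0\ga}+CM\sum_{\la<\la_0}\la^{1/2-C_0\ga}\le C\la_*^{-C_0\ga}+M/2 .
\]

Call $I_k$ \emph{active} if $\la_k\ge\la_0$. It suffices to find $\e_1$ and $M_0$ such that any $M_0$ consecutive intervals have an initial segment in which less than a quarter are active. Indeed, the number of active intervals is then at most $M/4+M_0$.

Suppose this fails. We get a sequence of solutions $F_\nu$ with consecutive good intervals $I_{k,\nu}=[t_{k,\nu},t_{k+1,\nu}]$, $k\le\nu$, on which $\|u_\nu\|_4\le1/\nu$. We take all limits in $\nu$ along a fixed free ultrafilter. Then infinitely many indices $k$ are active in the limit. Let $\cH$ be the Hilbert space of bounded sequences in $L^2\times L^2$, with inner product $\lim_\nu\LR{\cdot,\cdot}$ and modulo null sequences. Put $\mathbf f_k=(f_\nu(t_{k,\nu}))_\nu\in\cH$.

(2) \emph{Packets.} There are $K$ and $\eta_*>0$ such that for each active $k$ we can find packets $\psi_{k,\nu}$, of sizes $\te_{k,\nu}$ and at times in $I_{k,\nu}$, with
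\EQ{\label{event}
\te_{k,\nu}^2|I_{k,\nu}|\ge\eta_*,\qquad|\LR{\mathbf f_k,\boldsymbol\psi_k}|\ge\eta_*,\qquad\boldsymbol\psi_k:=(\psi_{k,\nu}(0))_\nu .}
Otherwise, by Lemma \ref{lem:Z}(a), there is a sequence of active intervals on which the free evolution $F^0$ from the left endpoint has $Z_K\to0$ for every $K$. By Proposition \ref{prop:tri}(b), the Duhamel integral of $nu^0$ tends to $0$ in $V^2$. That of $n(u-u^0)$ can be absorbed, since the interval is good. So $\cU-\cU^0\to0$, and then $\cN-\cN^0\to0$, in $V^2$. Also $m_\la(\cN^0)\to0$ for each $\la$. This contradicts activity.

Moreover $\boldsymbol\psi_k\rightharpoonup0$ in $\cH$. Indeed, let $\mathbf g=(g_\nu)\in\cH$. The rescaled function $P_Re^{itH}g_\nu$ is Lipschitz, so $|\LR{\mathbf g,\boldsymbol\psi_k}|\ge\e$ implies $Z_K(e^{itH}g_\nu;I_{k,\nu})\ges_\e1$. By Lemma \ref{lem:Z}(b) this holds for only finitely many $k$. We reach a contradiction if we find a closed subspace, containing infinitely many $\boldsymbol\psi_k$, on which the projections of $\mathbf f_k$ converge strongly.

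Suppose $\lim_\nu\te_{j,\nu}>0$. Then $\LR{\mathbf f_k,\boldsymbol\psi_j}$ is independent of $k$. Indeed, within a bounded distance of the time of the packet the Duhamel integral tends to $0$, because $\|u_\nu\|_4\to0$. Further away it is small by \eqref{inact} and Lemma \ref{lem:Z}(c). If there are infinitely many such $j$, their span is the required subspace. So we may assume $\te_{j,\nu}\to0$ for infinitely many active $j$.

(3) \emph{Frames.} Fix one of these packets, with size $\te_\nu\to0$, axis $\om_\nu$, center frequency $r_\nu\om_\nu$ and position $(t_\nu,x_\nu)$. Define $\eta_\nu$ by $r_\nu=\sinh\eta_\nu$ for a Klein-Gordon packet. For a sound packet, orient $\om_\nu$ so that $r_\nu>0$ and use \eqref{col} with $r_0=r_\nu$. Starting from $\eta_\nu$, apply the reflections $\eta\mapsto\pm2a-\eta$ repeatedly, omitting a reflection when it fixes $\lim_\nu\eta$. This produces a path. Each vertex is a Klein-Gordon index $j$, with carrier $r^j_\nu=\sinh\eta$. Each edge is a sound index, whose carrier is the difference of the two adjacent ones as in \eqref{col}. An edge with its two vertices is a triple. Within each type the limiting carriers are distinct, and the limiting sound carriers stay away from $0$.

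With $y=x-x_\nu$ and $y^1=y\cdot\om_\nu$, define the unitary maps
\[G^j_\nu g=e^{-it_\nu H}\big[e^{ir^j_\nu y^1}\te_\nu^2\,g(\te_\nu^2y^1,\te_\nu y')\big].\]
The \emph{frame} of the packet is the orthogonal sum over $j$ of the subspaces $\{(G^j_\nu g)_\nu:g\in L^2\}$ of $\cH$. It contains the packet.

Two frames are equal or orthogonal. Indeed, suppose that two elements with $\hat g\in C_c^\I$ are not orthogonal. Their Fourier supports must overlap in a fixed proportion. So the sizes are comparable, the axes agree up to sign and $O(\te_\nu)$, and the carriers agree up to $O(\te_\nu^2)$. By dispersion and non-stationary phase, the rescaled times and positions differ by $O(1)$. Then all carriers of the two paths agree up to $O(\te_\nu^2)$, and the maps $(G^j_\nu)^{-1}G'^{j'}_\nu$ converge strongly to unitary operators.

We shall show that the projection of $\mathbf f_k$ to each frame has constant norm and converges. By dominated convergence, the projections to the orthogonal sum of the frames then converge too, which completes the proof.

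(4) \emph{The limit equation.} Let $\tau_k=\lim_\nu\te_\nu^2(t_{k,\nu}-t_\nu)\in[-\I,\I]$. The interval $(\tau_1,\sup\tau_k)$ is non-empty by \eqref{event}. On it, let $g_j(\tau)$ be the weak limit of $(G^j_\nu)^{-1}f_\nu(t_\nu+\tau/\te_\nu^2)$, taking the component of the type of $j$. The convergence is locally uniform in $\tau$, since $nu$ and $u^2$ are bounded in $L^1$. Let $A_j$ be the function with profile $g_j$ for the limit of the phase \eqref{phase}.

Test \eqref{first} against $\psi=e^{itH}G^j_\nu g$ with $\hat g\in C_c^\I$. Up to an arbitrarily small error we may restrict to finitely many $(\la,\mu_1,\mu_2)$. By Proposition \ref{prop:tri}(b) and the proof of Lemma \ref{lem:Z}(c), all cells are negligible except those whose plate overlaps the Fourier support of $\psi$ in a fixed proportion. These have $\te\sim\te_\nu$. By Lemma \ref{lem:dec}(b) they lie within a bounded rescaled distance of one of the triples containing $j$.

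Thus, again up to a small error, only the terms of these triples remain, with the other two factors cut off to large fixed rescaled neighborhoods of their carriers. After rescaling, these factors are bounded in $L^2$ and converge locally uniformly. The carrier phases cancel exactly. So we can pass to the limit and then remove the cutoffs.

We find that $A$ solves \eqref{3w}. For a triple labeled as in \eqref{col}, the terms in $N_0,N_1,N_2$ are $-i/(2\sqrt2)$ times
\[\frac{\al|r_0|}{\LR{r_1}\LR{r_2}}A_1\bar A_2,\qquad\frac{A_0A_2}{\LR{r_2}},\qquad\frac{\bar A_0A_1}{\LR{r_1}} .\]
Condition (iii) is the relation $\al|r_0|=\LR{r_1}-\LR{r_2}$, and (i) holds since $|r_0|$ is bounded below. The carriers grow exponentially along the path, so (ii) holds with $\varpi_j=\LR{r_j}^{-1/3}$. The $V^p$ bounds with $p=q'<2$ follow from Proposition \ref{prop:tri}(a) and weak lower semicontinuity.

The projection of $\mathbf f_k$ to the frame is $(g_j(\tau_k))_j$, understood as a limit if $\tau_k$ is an endpoint. When $\tau_k=\pm\I$, this follows from \eqref{inact} and Lemma \ref{lem:Z}(c). By Proposition \ref{prop:3w}, these projections have constant norm and converge as $k\to\I$.
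\end{proof}

\section{Proof of Theorem \ref{thm1}}

We first show that the small loss in Proposition \ref{prop:disp} cannot prevent radiation. Then we prove a scattering criterion, and finally we construct the soliton-like limit when the criterion fails.

\begin{lem}\label{lem:rad}
Let $\ga$ be small. If $\|F(t)\|_2\le E_*$ and $\|u(t)\|_4\le\e_1$ for $t\ge0$, and $f(t)\rightharpoonup0$ as $t\to\I$, then $F=0$.
\end{lem}

\begin{proof}
Let $\la(T)=\la_*([0,T])$, $T\ge2$, and suppose $\la=\la(T)<1$. By the definition of $m_\la$, we have $|\LR{\cN(0),P_\la g}|\ges\la^\ga$, where $g$ is the Duhamel integral over a subinterval of $[0,T]$ of a product of two test waves, localized to frequency $\sim\la$. Here $\|g\|_2\les\la^{-\ga}$ by \eqref{nl}, and $\|g\|_1\les T^2$.

Since $f\rightharpoonup0$, this inner product is a multiple of $\int_0^\I\LR{Du^2,e^{it\al D}P_\la g}dt$. We split the integral at $T^L$. We use Proposition \ref{prop:disp} with \eqref{nl} before this time, and with \eqref{decay} after it:
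\[
\la^\ga\les\la^{1-2\ga}\la(T^L)^{-C_0\ga}+T^C\sum_{\text{dyadic }T'\ges T^L}T'^{\,C_0\ga-\de_1}.
\]
If $C_0\ga\le\de_1/2$ and $L$ is large, independently of $\ga$, the last term is $\les T^{-1}\les\la$. Thus $\la(T)^{-1}\les\la(T^L)^{-2C_0\ga}$. Take $\ga$ so small that $2C_0\ga L<1$. Iterating and using $\la(T)^{-1}\les T$, we see that $\la(T)$ is bounded below. Hence $F\in V^2([0,\I))$ and $f(t)\to0$ strongly. Then $E=0$, and $F=0$ since the energy is coercive near $0$.
\end{proof}

\begin{prop}\label{prop:crit}
Let $F$ be bounded for $t\ge0$, and suppose that
\EQ{\label{avg}\lim_{L\to\I}\sup_{t\ge0}\frac1L\int_t^{t+L}\|u(s)\|_4^4ds=0 .}
Then (a) of Theorem \ref{thm1} holds.
\end{prop}

\begin{proof}
Let $t_1<t_2<\cdots$ be the integers $t\ge0$ such that $\sup_{[t,t+1]}\|u\|_4>\e_1$. By \eqref{avg} and the uniform continuity of $u$ in $L^4$, they have upper Banach density zero. Suppose that there are infinitely many.

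For a block $\mathcal B$ of consecutive indices, let $h(\mathcal B)$ be the point of least norm in the convex hull of $\{f(t_k):k\in\mathcal B\}$. The numbers $d_j=\limsup_k\|h([k,k+j))\|_2$ decrease to a limit $d$. Choose blocks $\mathcal B_\nu$ of length $\nu$, tending to infinity, such that $h_\nu=h(\mathcal B_\nu)$ has norm $\ge d-1/\nu$. For any sub-blocks $\mathcal B'_\nu\subset\mathcal B_\nu$ of length $j$, minimality gives
\EQ{\label{nr}
\limsup_\nu\|h(\mathcal B_\nu')-h_\nu\|_2^2\le\limsup_\nu\big(\|h(\mathcal B'_\nu)\|_2^2-\|h_\nu\|_2^2\big)\le d_j^2-d^2 .}

For each $k$ choose $x_k$ such that $\int_{|x-x_k|<1}u^2\ges_{\e_1}1$ at some time in $[t_k,t_k+1]$. For $\hat g\in C_c^\I(\R^3\setminus0)$ put $g_k=e^{-it_kH}g(\cdot-x_k)$. Since the density is zero, there are $j_\nu\to\I$ such that the first half of $\mathcal B_\nu$ contains $j_\nu$ indices with $t_{k+1}-t_k\ge j_\nu$. The corresponding $g_k$ are asymptotically orthogonal, so the average of $|\LR{h_\nu,g_k}|^2$ over them tends to $0$. By a diagonal argument we can pick one such index $k=k_\nu$ with $\LR{h_\nu,g_{k_\nu}}\to0$ for all $g$.

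Along a subsequence, $F(t_{k_\nu}+\cdot,x_{k_\nu}+\cdot)$ converges weakly to a solution $F_\I\ne0$, with $\|u_\I(t)\|_4\le\e_1$ for $t\ge1$. Fix $j\ge1$. By Proposition \ref{prop:disp}, a subinterval of $[t_{k_\nu},t_{k_\nu+j}]$ of length $T\ge1$ is a union of $\les jT^{C_0\ga}$ good intervals. We use \eqref{decay} on dyadic intervals for the sound component. For the other component we use $\|nu\|_1\les1$ and the $t^{-3/2}$ decay. For fixed $T$ and large $\nu$ this gives
\[|\LR{f(t_{k_\nu+j})-f(t_{k_\nu}+T),g_{k_\nu}}|\les_gjT^{-\de}.\]
The same estimates show that $f_\I(T)$ has a weak limit $f_+$ as $T\to\I$. Hence $\LR{f(t_{k_\nu+j}),g_{k_\nu}}\to\LR{f_+,g}$ for every $j\ge1$. Taking $\mathcal B_\nu'=(k_\nu,k_\nu+j]$ in \eqref{nr}, we get $\|f_+\|_2^2\le d_j^2-d^2$ for all $j$. So $f_+=0$, contradicting Lemma \ref{lem:rad}.

Thus $\|u(t)\|_4\le\e_1$ for $t\ge t_0$ and some $t_0$. Since $\e_1$ can be taken arbitrarily small, $\|u(t)\|_4\to0$. Now assume \eqref{low}, where we may take $\sigma\le1$, and choose $\ga<\sigma/3$. By \eqref{first}, $\|P_\la\cN(t_0)\|_2\les\la^\sigma+\la t_0$. So by \eqref{nl}, $\la_*([t_0,T])$ is bounded below uniformly in $T$. Proposition \ref{prop:disp} gives $F\in V^2([t_0,\I))$, and hence $f(t)$ converges.
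\end{proof}

Clearly (a) and (b) exclude each other. The next proposition therefore completes the proof of Theorem \ref{thm1}.

\begin{prop}
If $F$ is bounded for $t\ge0$ and \eqref{avg} fails, then (b) of Theorem \ref{thm1} holds.
\end{prop}

\begin{proof}
(1) \emph{An invariant measure.} Let $\mathcal K$ be the weak closure of $\{F(t,\cdot+x):t\ge0,x\in\R^3\}$, which is compact and metrizable. Let $\mathcal K_\I$ be the set of non-zero limit points as $t\to\I$. Take intervals $J_\nu$ with $|J_\nu|\to\I$ on which the average of $\|u\|_4^4$ is bounded below. Push forward $|J_\nu|^{-1}dtdx$ on $J_\nu\times\R^3$ by $(t,x)\mapsto F(t,\cdot+x)$.

These measures are locally bounded on $\mathcal K\setminus0$. A vague limit $\mathbb M$ is supported in $\mathcal K_\I$ and is invariant under translations and under the flow. It gives positive mass to $\{u\ne0\}$, and by lower semicontinuity $\int_{|x|<1}e_0$ is $\mathbb M$-integrable.

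For $G\in\mathcal K_\I$ let $X(G)$ be the coordinatewise least median of its density $e_0$. This Borel map commutes with translations, so it identifies $\mathcal K_\I$ with $\{X=0\}\times\R^3$. Under this identification $\mathbb M=\bar{\mathbb M}\otimes dx$. The measure $\bar{\mathbb M}$ is invariant under the recentered flow, and $\int\|G\|_2^2d\bar{\mathbb M}<\I$. Every non-zero solution has $\inf_t\|G(t)\|_2>0$, and the invariant sets $\{\inf_t\|G(t)\|_2\ge\e\}$ have finite measure. We restrict to one of them and take an ergodic component. This gives an ergodic probability measure, with expectation $\mathbb E$, such that $\mathbb E\|u\|_4^4>0$.

From now on $(u,n)$ is a sample and $X(t)$ is its center. The energy is almost surely constant. Since $\LR{u,\dot u}$ is bounded, its derivative has mean zero, which gives $E=\mathbb E\int(2\dot u^2+(n^2+|w|^2)/2)>0$.

(2) \emph{The velocity.} The first and third conditions in \eqref{sol} hold almost surely by Birkhoff's theorem. The density $e=e_0-nu^2$ satisfies
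\EQ{\label{enl}\p_te+\na\cdot\mathbf j=0,\qquad\mathbf j=-2\dot u\na u+\al(n-u^2)w .}
Let $c=E^{-1}\mathbb E\int\mathbf j$. By \eqref{ext}, $|X(t)|\le|t|+O(1)$. Take $\chi\in C_c^\I$ with $\chi(x)=x$ for $|x|\le2$. By \eqref{enl}, \eqref{ext} and Birkhoff's theorem, $\int\chi(x/t)e(t)\,dx\to cE$ as $t\to\pm\I$. Hence, for every $R$,
\[|X(t)/t-c|\les o(1)+\Big(\int_{|x-X(t)|>R}e_0\Big)^{1/2}.\]
This gives the second condition in \eqref{sol}. The last integral has a law independent of $t$, so we also get
\EQ{\label{line}\mathbb E\int_{|x-ct|>\de|t|}u^2\,dx\to0\quad(t\to\pm\I)\quad\text{for every }\de>0.}

(3) \emph{The velocity is not supersonic.} Suppose $|c|>\al$. Let $\eta_0$ be a radial cutoff equal to $1$ near $0$, and let $\chi_R(\xi)=\eta_0(\xi)-\eta_0(R\xi)$. Since $\cN$ is bounded, \eqref{first} gives
\[\int\frac{\chi_R(\xi)}{|\xi|^2}\Big|\int_0^Le^{-i\al t|\xi|}\widehat{u^2}(t,\xi)dt\Big|^2d\xi\les R^4 .\]
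Take $L=R^4$, expand the square and use stationarity:
\EQ{\label{corr}
\int_{-L}^L\Big(1-\frac{|t|}L\Big)\mathbb E\iint k_R(t,x-y)u^2(t,x)u^2(0,y)\,dxdydt\les1,}
where, for a Schwartz function $g$ with $\int g=1$,
\[k_R(t,x)=\frac1{|x|}\int_{\al t-|x|}^{\al t+|x|}\big(g(s)-R^{-1}g(s/R)\big)ds .\]
We have $|k_R|\les\LR t^{-1}$ uniformly in $R$. Let $\de=(|c|-\al)/2$. By \eqref{line}, the region $|x-y-ct|>\de|t|$ contributes $o(\log R)$ to \eqref{corr}. In the complementary region the interval of integration contains $[-\de|t|,\de|t|]$, so for $|t|\ge1$
\[k_R\ge C^{-1}|t|^{-1}1_{|t|\le R}-C\big(t^{-2}+\min(R^{-1},Rt^{-2})\big).\]
The error is integrable uniformly in $R$. The time average of $\mathbb E\|u(t)\|_2^2\|u(0)\|_2^2$ tends to $(\mathbb E\|u\|_2^2)^2>0$. So the left side of \eqref{corr} is $\ges\log R$ for large $R$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

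It remains to exclude soliton-like solutions below the ground state. Let $m=\|Q\|_2^2$. The sharp Gagliardo-Nirenberg inequality \cite{W} is
\EQ{\label{GN}\|u\|_4^4\le\frac4{3\sqrt3\,m}\|u\|_2\|\na u\|_2^3\le\frac{\|u\|_{H^1}^4}{4m}.}
Testing it on $e^{-|x|}$ gives $m\le32\pi/(3\sqrt3)$. Since $E\ge\|u\|_{H^1}^2-\frac12\|u\|_4^4$, the hypotheses of (a) are equivalent to
\EQ{\label{well}E<2m,\qquad\|u\|_{H^1}^2<4m .}
This set is invariant, and on it $\|u\|_{H^1}^2\le2E$ and $\|F\|_2^2\sim E$. So the solution is global and bounded. By the Brezis-Lieb lemma its weak limits satisfy \eqref{well} too. In view of Theorem \ref{thm1} and time reversal, it suffices to derive a contradiction from a soliton-like solution satisfying \eqref{well}, with velocity $(c,0,0)$, $0\le c\le\al$.

\subsection{Virial identities}
Put
\[
\be=c/\al,\quad k=c\al,\quad s=1-c^2,\quad\rho=u^2,\quad\nu=n-u^2,\quad\zeta=w_1-k\nu .
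\]
We parametrize the hyperplane $t=\tau+cx_1$ by $x=(x_1,x')$. Its tangential derivative in $x_1$ is $\p_*=\p_1+c\p_t$, and the tangential gradient of $\fy$ is $(\zeta,w')$. From now on all integrals, norms and Fourier transforms are taken on this hyperplane, and all integrals, including $E$, are divided by $m$. Let
\[M=\int u^2,\qquad X=\int(\p_*u)^2,\qquad B=\int|\na'u|^2,\qquad L=\int u^4 .\]
For smooth compactly supported data, \eqref{enl} gives $E=\int(e-c\,\mathbf j_1)$, that is,
\EQ{\label{tilt}
E=M+X+B-\frac L2+\int\Big(s\dot u^2+\frac{\zeta^2+|w'|^2+(1-k^2)\nu^2}2\Big).}
The same identity holds for every tilt in $[0,c]$, so by continuity $M+X+B<4$. We apply this also to the small solutions in \eqref{ext}, which controls the tails uniformly. By approximation, \eqref{tilt} and $M+X+B<4$ then hold for our solution, for almost every $\tau$. With \eqref{sol} we also get, for every $\de>0$,
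\EQ{\label{tube}\int_0^T\int_{|x-(ct,0,0)|>\de T}e_0\,dxd\tau=o(T).}

Fix a non-zero $\vartheta\ge0$ in $C_c^\I(0,1)$, and write $g\approx0$ if $\int\vartheta(\tau/T)g\,d\tau=o(T)$. By \eqref{sol} and \eqref{tube}, $L\not\approx0$. The momentum law is $\p_tp_i+\sum_j\p_jT_{ij}=0$, where
\begin{gather*}
p=-2\dot u\na u+\frac{nw}\al,\qquad T_{ij}=2\p_iu\p_ju+w_iw_j+\de_{ij}\cL,\\
\cL=\dot u^2-|\na u|^2-u^2+\frac{n^2-|w|^2}2 .
\end{gather*}
We multiply the law for $p_1-ce$ by $x_1-ct$, the law for $p'$ by $x'$, and the equation for $u$ by $u$. In each case we insert $\vartheta(\tau/T)$ and a cutoff to $|x-(ct,0,0)|\les\de T$. By \eqref{tube} the errors are $O(\de T)+o(T)$, and $\de$ is arbitrary. Thus
\EQ{\label{vir}
&2X+\int\big(\zeta(w_1-\be n)+s\cL\big)\approx0,\qquad2B+\int(|w'|^2+2\cL)\approx0,\\
&\int(\dot u^2-|\na u|^2-u^2+nu^2)\approx0 .}
In the tilted coordinates, $\p_\tau\fy=-\al\nu$ and $\p_\tau(n-kw_1)=-\al(\p_*w_1+\na'\cdot w')$. Let $\mu$ be a bounded real even Fourier multiplier. We differentiate $\LR{\mu\fy,n-kw_1}$, restricted to $|\xi|\ge1/(\de T)$. This quantity is $O(\de T)$, and the lower frequencies are negligible by \eqref{tube}. We obtain
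\[
I_0[\mu]:=\LR{\mu\nu,(1-k^2)\nu+\rho-2k\zeta}-\LR{\mu\zeta,\zeta}-\LR{\mu w',w'}\approx0 .
\]
For $\mu=1$ this reads $\int(n\nu-|w|^2)\approx0$. Together with the last relation in \eqref{vir}, it gives $2\int\cL\approx-\int nu^2=-L-\LR{\nu,\rho}$. Hence
\begin{align*}
I_1&:=2X+\LR{\zeta,\zeta-(\be-k)\nu-\be\rho}-\tfrac s2(L+\LR{\nu,\rho})\approx0,\\
I_2&:=2B+\|w'\|_2^2-L-\LR{\nu,\rho}\approx0 .
\end{align*}
With $y=\xi_1^2/|\xi|^2$, we set
\[\Psi=\frac2sI_1+3I_2+I_0[3-2y]\approx0 .\]
Lemma \ref{lem:var} below states that $\Psi\ges(2-E)L^2$. This forces $L\approx0$, which is the desired contradiction.

\subsection{Variational estimates}
Let $r=\sqrt{MX}$. Scaling each variable separately in \eqref{GN} gives $L\le2rB$. We have $r<1$. Otherwise some multiple $\te u$, $\te\le1$, has $r=1$, and hence $M+X+B-L/2\ge2$. But this quantity increases with $\te\in[0,1]$, and it is less than $2$ for $\te=1$.

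\begin{lem}\label{lem:an}
With the unitary Fourier transform,
\[Y:=\int\frac{|\xi_1|}{|\xi'|}|\hat\rho|^2d\xi\le\frac{16m}{9\pi^2}\sqrt{MB}\,X\le3.486\,r\sqrt{XB}.\]
\end{lem}

\begin{proof}
In this proof the integrals are not normalized. We use three sharp inequalities:
\begin{align*}
&\|g\|_{L^6(\R)}^6\le4\pi^{-2}\|g\|_2^4\|g'\|_2^2&&\text{\cite{Na}},\\
&\LR{g,D^{-1}g}_{L^2(\R^2)}\le\pi^{-1/2}\|g\|_{4/3}^2&&\text{\cite{Li}},\\
&\|g\|_{L^4(\R^2)}^4\le\tfrac{16}{27}\|\mathcal Fg\|_{4/3}^4&&\text{\cite{Be}},
\end{align*}
where $\mathcal Fg=\int e^{-2\pi ix\xi}g\,dx$. We combine the last one with H\"older's inequality with the weight $\ka+4\pi^2|\xi|^2$, and optimize in $\ka$. This gives $\|g\|_4^4\le\frac{16}{27\pi}\|g\|_2^2\|\na g\|_2^2$ on $\R^2$.

On $\R$, let $\mathsf H$ be the Hilbert transform. From $\int(\rho+i\mathsf H\rho)^3=0$ we get $\int\rho(\mathsf H\rho)^2=\frac13\int\rho^3$. Hence
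\[
\||\p|^{1/2}\rho\|_2^2=2\Big|\int u'u\,\mathsf H\rho\Big|\le\frac2{\sqrt3}\|u'\|_2\|u\|_6^3\le\frac4{\sqrt3\,\pi}\|u\|_2^2\|u'\|_2^2 .
\]
Put $g(x')=\|u\|_{L^2_{x_1}}$ and $h(x')=\|\p_*u\|_{L^2_{x_1}}$. Since the kernel of $D^{-1}$ is positive,
\[
Y\le\frac4{\sqrt3\,\pi^{3/2}}\|gh\|_{4/3}^2\le\frac4{\sqrt3\,\pi^{3/2}}\|g\|_4^2X\le\frac{16}{9\pi^2}\sqrt{MB}\,X .
\]
Normalizing produces the factor $m$, and $512/(27\sqrt3\,\pi)<3.486$.
\end{proof}

\begin{lem}\label{lem:var}
If $\al\le1/15$, then $\Psi\ge2(2-E)r^2\ges(2-E)L^2$.
\end{lem}

\begin{proof}
(1) Note that $|\hat\zeta|^2+|\hat w'|^2=|\hat\zeta|^2/y$, $c^2=k\be$ and $k\le1/225$. Collecting terms, $\Psi=4X/s+6B-4L+\int q\,d\xi$, where
\begin{align*}
q={}&\frac{1+c^2}s|\hat\zeta|^2+(3-2y)(1-k^2)|\hat\nu|^2-2\Big(\frac{\be(1-k^2)}s+2k(1-y)\Big)\operatorname{Re}\hat\zeta\bar{\hat\nu}\\
&-\operatorname{Re}\Big(\frac{2\be}s\hat\zeta+(1+2y)\hat\nu\Big)\bar{\hat\rho}.
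\end{align*}
Put $z=\sqrt{(1+c^2)/s}\,|\hat\zeta|$ and $v=\sqrt{1-k^2}\,|\hat\nu|$. We use $\be^2(1-k^2)\le1-c^4$ and
\[4(1-y)zv\le3\big[(z-v)^2+2(1-y)v^2\big]\]
to get
\[q\ge(1-3k)\big[(z-v)^2+2(1-y)v^2\big]-\frac{2z+(1+2y)v}{\sqrt{1-k^2}}|\hat\rho| .\]
This proves the lemma if $r=0$, so let $r>0$. We also have $|\hat\zeta|^2\ge(1-3k)z^2$. For any $l>0$, minimizing over $z,v$ gives
\[q+l\big(v^2+|\hat\zeta|^2/y\big)\ge-\frac{h\,|\hat\rho|^2}{(1-3k)(1-k^2)}\ge-1.014\,h\,|\hat\rho|^2,\]
where, with $p=y(1-y)$,
\[
4h=\frac1{3+l}+y\,\frac{17+8l+4y(1+l)+4y^2+\frac{l-2+2y}{3+l}}{2p+l(3-y+l)} .
\]
In the last fraction the numerator is at most $(2+l)(\frac{17}2+4y)$, and the denominator is at least $(2+l)(p+l)$. Moreover
\[p+l\ge2\sqrt{p(1-p)l(1+l)},\qquad(\tfrac{17}2+4y)^2\le163(1-p).\]
The second inequality is the Cauchy-Schwarz inequality, since $1-p=\frac34+(y-\frac12)^2$. As $y/\sqrt p=|\xi_1|/|\xi'|$, we conclude that
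\[h\le\frac1{4(3+l)}+\frac{\sqrt{163}}{8\sqrt{l(1+l)}}\frac{|\xi_1|}{|\xi'|}.\]

(2) Choose $l=r^2(1+r^2)/(1-r^2)$. Then $3+l\ge2/(1-r^2)$, so $1.014/(4(3+l))\le(1-r^2)/7$. By \eqref{tilt}, $\int(v^2+|\hat\zeta|^2/y)\le2(E-M-X-B)+L$. Using $L\le2rB$ and Lemma \ref{lem:an}, we obtain
\[
\Psi\ge2l(2-E)+(4+2l)X+2lM-4l+PB-\frac{1.014\cdot3.486\sqrt{163}}{8\sqrt{l(1+l)}}\,r\sqrt{XB},
\]
where
\[P=6+2l-2r\Big(4+l+\frac{1-r^2}7\Big)=\frac{2(1-r)}{7(1+r)}(21+13r-9r^2-8r^3)>0 .\]
Since $(1.014\cdot3.486)^2\cdot163/256<8$, the sum of the last two terms in the bound for $\Psi$ is at least $-8r^2X/(Pl(1+l))$. Next,
\[4+2l=2l/r^2+2(1-r^2),\qquad X/r^2+M\ge2 .\]
So $\Psi\ge2l(2-E)\ge2(2-E)r^2$, provided $(1-r^2)Pl(1+l)\ge4r^2$. This condition reads
\[(1+r^2)(1+r^4)(21+13r-9r^2-8r^3)\ge14(1+r)^2 .\]
The difference of the two sides is
\[(7-15r-2r^2+5r^3+12r^4+5r^5)+r^6(12+5r-9r^2-8r^3).\]
The second term is non-negative on $[0,1]$. The first decreases on $[0,\frac12]$. At $r=\frac12+d$, $d\ge0$, its Taylor expansion shows that it is at least $\frac12-6d+29d^2>0$. Finally $L\le2rB\le8r$.
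\end{proof}

This proves part (a) of Theorem \ref{thm2}, and part (b) is the cited result of \cite{GNW2}.

\end{document}
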